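\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,tikz,float}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{defi}[lemma]{Definition}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}

\DeclareMathOperator{\Pl}{Pl}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Sch}{\mathfrak{S}}
\newcommand{\Up}{\Upsilon}
\newcommand{\one}{\mathbf{1}}

\title{The frozen boundary of the Schubert--Plancherel measure is a cycloid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Cauchy identity for Schubert polynomials defines a probability measure on permutations, analogous to the Plancherel measure on partitions. Morales, Pak and Panova conjectured that the matrix of a random permutation with this distribution has a parabolic frozen region. We prove that the frozen region exists, and that its boundary is an arch of a cycloid rather than a parabola. The measure is also the law at half time of a random sorting network with Macdonald's weights. We find the upper frozen boundary of this network at all times, and the limiting trajectories of the wires that reach the top. The proof encodes a permutation as a subprobability on the unit square which is determined by its two marginals.
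\end{abstract}

\section{Introduction}
Let $S_n$ be the symmetric group, $w_0$ its longest element, and $N=\binom n2$. For $u\in S_n$ let $\Up_u=\Sch_u(1,\ldots,1)$ be the principal specialization of the Schubert polynomial of $u$. The Cauchy identity gives $\sum_u\Up_u\Up_{uw_0}=2^N$, so that
\[\Pl_n(u):=2^{-N}\,\Up_u\Up_{uw_0}\]
is a probability measure on $S_n$. We call it the \emph{Schubert--Plancherel measure}. By a result of Bergeron and Billey \cite{BB}, it is the law of the permutation read from one half of a uniform double rc-graph of $w_0$. Stanley \cite{St} used the same identity to bound the largest value of $\Up_u$.
\smallskip

For the classical Plancherel measure, Logan and Shepp \cite{LS} and Vershik and Kerov \cite{VK} proved that a random partition has a limit shape. Their starting point is the hook length formula, and no such formula is available for $\Up_u$. Morales, Pak and Panova \cite[Section 4.4]{MPP} simulated $\Pl_{50}$ with a Markov chain, and conjectured that the permutation matrix has a parabolic frozen region. To our knowledge the conjecture has remained open. Two related models have been studied since then. Morales, Panova, Petrov and Yeliussizov \cite{MPPY} found the limit of a measure built from Grothendieck polynomials, and Anderson, Panova and Petrov \cite{APP} simulated the measure proportional to $\Up_u$. Neither of these measures is $\Pl_n$.
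\smallskip

The measure $\Pl_n$ also arises from sorting networks, that is, reduced words of $w_0$. Angel, Holroyd, Romik and Vir\'ag \cite{AHRV} conjectured that the half-way permutation of a uniform sorting network is supported on a disc. This was proved by Dauvergne and Vir\'ag \cite{DV}, and Dauvergne \cite{Da} later obtained the full scaling limit. A second natural distribution comes from an identity of Macdonald \cite{Mac}: the word $(a_1,\ldots,a_N)$ receives probability $a_1\cdots a_N/N!$. Young \cite{Yo} constructed a growth process that samples it; see also \cite{BHY}. If we apply the letters of such a word, in order, at $N$ uniform random times in $[0,1]$, we obtain a process $(u_t)_{t\in[0,1]}$ in $S_n$. We call it the \emph{Macdonald network}. The law of $u_{1/2}$ is $\Pl_n$.
\medskip

In this paper we determine the frozen boundary. The \emph{dots} of $u\in S_n$ are the points $(i/n,u(i)/n)$. A point of $[0,1]^2$ is \emph{frozen} if it has a neighbourhood which, with probability tending to $1$, contains no dot. Consider the cycloid, scaled to fit the unit square,
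\[\mathcal C:=\left\{\left(\frac{\phi-\sin\phi}{2\pi},\ \frac{1-\cos\phi}{2}\right):\ 0\leq\phi\leq2\pi\right\},\]
and let $\Omega$ be the closed region between $\mathcal C$ and the segment $[0,1]\times\{0\}$.

\begin{theorem}\label{main1}
Let $u$ have law $\Pl_n$ and let $\epsilon>0$. With probability tending to $1$, every dot of $u$ is within distance $\epsilon$ of $\Omega$, and every point of $\mathcal C$ is within distance $\epsilon$ of a dot. All points outside $\Omega$ are frozen, and no point of the boundary of $\Omega$ is frozen.
\end{theorem}

In particular the convex hull of the dots converges to $\Omega$. The frozen region predicted in \cite{MPP} therefore exists, but it is not parabolic: $\mathcal C$ has vertical tangents at both ends, and a parabola has no two parallel tangents. The region above $\mathcal C$ has area $1/4$; see Figure \ref{fig}.

\begin{figure}[H]
\centering
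\begin{tikzpicture}[scale=4]
\fill[lightgray] plot[domain=0:360,samples=120,variable=\p] ({\p/360-sin(\p)/6.283185},{(1-cos(\p))/2}) -- cycle;
\draw[thick] plot[domain=0:360,samples=120,variable=\p] ({\p/360-sin(\p)/6.283185},{(1-cos(\p))/2});
\draw[dashed] plot[domain=0:1,samples=60] (\x,{4*\x*(1-\x)});
\draw (0,0) rectangle (1,1);
\node at (0.5,0.45) {$\Omega$};
\node[below] at (0.5,0) {$i/n$};
\node[left] at (0,0.5) {$u(i)/n$};
\end{tikzpicture}
\caption{The region $\Omega$ under the cycloid. The parabola $y=4x(1-x)$ is dashed.}\label{fig}
\end{figure}

The cycloid is the case $t=1/2$ of a result on the whole network. For $t,y\in[0,1]$ put
\[X_n^+(t,y):=\tfrac1n\max\{i: u_t(i)\geq yn\},\qquad X_n^-(t,y):=\tfrac1n\min\{i: u_t(i)\geq yn\}.\]
Throughout the paper $\bar t:=1-t$ and $\theta:=1-2t$. Define
\begin{equation}\label{defG}
G(t,y):=\frac1{2\pi}\int_{\theta^2}^1\sqrt{\frac{p-\theta^2}{1-p}}\ \frac{\min(p,y)-py}{p(1-p)}\,dp.
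\end{equation}
This integral is elementary, and we evaluate it in Lemma \ref{closedform}.

\begin{theorem}\label{main2}
For the Macdonald network we have, in probability and uniformly in $(t,y)\in[0,1]^2$,
\[X_n^+(t,y)\to x^+(t,y):=1-ty+G(t,y),\qquad X_n^-(t,y)\to x^-(t,y):=\bar ty-G(t,y).\]
\end{theorem}

Think of $u_t(i)$ as the height of the wire $i$ at time $t$. We then obtain the trajectories of the wires that reach the top.

\begin{corollary}\label{main3}
Fix $s\in(0,1)$ and $t\in[0,1]$ with $t\neq s$, and let $L_s:=u_s^{-1}(n)$. Then $u_t(L_s)/n$ converges in probability to the unique $y\in[0,1]$ such that
\[x^+(t,y)=1-s\quad\mbox{if }t>s,\qquad\qquad x^-(t,y)=1-s\quad\mbox{if }t<s.\]
\end{corollary}

These results concern the outer boundary. We do not determine how the dots are distributed inside $\Omega$, and in particular we do not rule out interior holes. Nor do we find the lower boundary of the dots for $t\neq1/2$.
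\smallskip

The strategy resembles one step in the proof of De Stavola's limit shape theorem for the superplancherel measure on set partitions \cite{DS}. He represents a set partition by a subprobability on the unit square. He then identifies the limit by showing that a measure without crossings is fixed by its marginals. In \cite{DS} both the marginals and the absence of crossings follow from a product formula, through an entropy argument. Here we have no product formula, and we build a subprobability which has no crossings from the start, since it lives on the right-to-left maxima of $u$. Its weights are ratios of the numbers $\Up$, in the manner of Kerov's transition measure \cite{Ke}. With these weights the expectation of each marginal can be computed exactly. To prove concentration we combine an exact correlation inequality with an argument in the style of Stein's exchangeable pairs, as in \cite{Ch}.

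\subsection{Outline of the paper}
Section \ref{sec:prelim} collects the facts on Schubert polynomials that we use. Section \ref{sec:network} defines the Macdonald network and finds the law of the lowest dot. In Section \ref{sec:measures} we attach a measure on the unit square to a permutation and study its marginals. Section \ref{sec:convergence} contains the concentration argument and the proofs of Theorems \ref{main1} and \ref{main2} and of Corollary \ref{main3}.

\section{Preliminaries}\label{sec:prelim}
The facts stated without proof in this section are classical; see \cite{Mac} and \cite[Chapters 2 and 3]{Man}.

\subsection{Reminders on Schubert polynomials}
We regard $S_n$ as a subgroup of $S_{n+1}$ and compose permutations as functions. We write $s_i$ for the transposition $(i\ \ i+1)$ and $\ell(w)$ for the number of inversions of $w$. Let $\partial_if=(f-s_if)/(x_i-x_{i+1})$. The Schubert polynomials are defined by
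\[\Sch_{w_0}=x_1^{n-1}x_2^{n-2}\cdots x_{n-1},\qquad \Sch_{ws_i}=\partial_i\Sch_w\quad\mbox{if }w(i)>w(i+1).\]
The polynomial $\Sch_w$ is homogeneous of degree $\ell(w)$ and does not depend on $n$.

Write $w\lessdot_k w'$ if $w'=w\cdot(i\ j)$ for some $i\leq k<j$ and $\ell(w')=\ell(w)+1$. The condition on the length means that $w(i)<w(j)$ and that no $h$ with $i<h<j$ has $w(i)<w(h)<w(j)$. We use Monk's rule, the Cauchy identity and Macdonald's identity, which are respectively
\begin{align}
(x_1+\cdots+x_k)\,\Sch_w&=\sum_{w\lessdot_k w'}\Sch_{w'},\label{monk}\\
\sum_{w\in S_n}\Sch_w(x)\,\Sch_{ww_0}(y)&=\prod_{i+j\leq n}(x_i+y_j),\label{cauchy}\\
\ell(w)!\,\Up_w&=\sum_{(a_1,\ldots,a_{\ell(w)})}a_1\cdots a_{\ell(w)}.\label{macdonald}
\end{align}
In \eqref{monk} the permutation $w'$ need not belong to $S_n$. The sum in \eqref{macdonald} is over the reduced words of $w$, so $\Up_w=\Up_{w^{-1}}>0$.

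\subsection{The coinvariant algebra}
Let $H$ be the quotient of $\R[z_1,\ldots,z_n]$ by the ideal generated by the symmetric polynomials without constant term. The polynomials $\Sch_w(z)$, $w\in S_n$, form a basis of $H$. We write $\langle f\rangle$ for the coefficient of $\Sch_{w_0}$ in $f\in H$. We need four properties.
\begin{itemize}
\item Monk's rule holds in $H$, with the sum restricted to $w'\in S_n$.
\item The automorphism $z_j\mapsto-z_{n+1-j}$ of $H$ sends $\Sch_w$ to $\Sch_{w_0ww_0}$.
\item We have $\langle\Sch_v\Sch_{w_0w}\rangle=\delta_{v,w}$, and therefore
\begin{equation}\label{parseval}
\langle fg\rangle=\sum_{w\in S_n}\langle f\Sch_w\rangle\,\langle g\Sch_{w_0w}\rangle.
\end{equation}
\item For polynomials $g_1,\ldots,g_n$ in one variable,
\begin{equation}\label{det}
\langle g_1(z_1)\cdots g_n(z_n)\rangle=\det\big([z^{n-k}]\,g_j\big)_{j,k=1}^n.
\end{equation}
\end{itemize}
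Set $\alpha_t:=\prod_{j=1}^n(t-z_j)^{j-1}$ and $Z_k:=z_1+\cdots+z_k$.

\begin{lemma}\label{alpha}
For $w\in S_n$ we have $\langle\alpha_t\Sch_w\rangle=t^{\ell(w)}\Up_w$.
\end{lemma}
\begin{proof}
By \eqref{cauchy}, $\sum_wt^{\ell(w)}\Up_w\Sch_{ww_0}(z)=\prod_j(t+z_j)^{n-j}$. The automorphism turns this into the identity $\sum_wt^{\ell(w)}\Up_w\Sch_{w_0w}=\alpha_t$ in $H$. Now pair both sides with $\Sch_w$.
\end{proof}

Let $V:=\R[z]/(z^n)$. The right side of \eqref{det} is an alternating $n$-linear form on $V$.

\begin{lemma}\label{matrix}
Suppose that $\Gamma=g_1(z_1)\cdots g_n(z_n)$ satisfies $\langle\Gamma\rangle=1$. Then $g_1,\ldots,g_n$ is a basis of $V$. Define the matrix $M$ by $zg_j=\sum_kM_{kj}g_k$ in $V$. Then
\[\langle z_j\Gamma\rangle=M_{jj},\qquad\langle Z_m^2\Gamma\rangle-\langle Z_m\Gamma\rangle^2=\sum_{j\leq m<k}M_{jk}M_{kj}.\]
\end{lemma}
\begin{proof}
The $g_j$ form a basis because their determinant is $1$. Since the form is alternating,
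\[\langle z_j\Gamma\rangle=M_{jj},\qquad\langle z_j^2\Gamma\rangle=\sum_{k=1}^nM_{jk}M_{kj},\qquad\langle z_jz_k\Gamma\rangle=M_{jj}M_{kk}-M_{jk}M_{kj}\quad(j\neq k).\]
Summing over $j,k\leq m$ gives the last formula.
\end{proof}

\section{The Schubert--Plancherel measure}\label{sec:network}
\subsection{An interpretation by sorting networks}
\begin{defi}
Choose a reduced word $(a_1,\ldots,a_N)$ of $w_0$ with probability $a_1\cdots a_N/N!$. Independently, let $\tau_1<\cdots<\tau_N$ be the ordered values of $N$ independent uniform variables on $[0,1]$. The \emph{Macdonald network} is the process
\[u_t:=s_{a_r}\cdots s_{a_1},\qquad\mbox{where }r=\#\{j:\tau_j\leq t\}.\]
\end{defi}
The probabilities sum to $1$ by \eqref{macdonald}, since $\Up_{w_0}=1$. A letter $a$ exchanges the wires at heights $a$ and $a+1$. As the word is reduced, the wire with the smaller label moves up, and it stays above the other one from then on.

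\begin{proposition}\label{law}
Let $0\leq s\leq t\leq1$, and let $u=v'v$ with $\ell(u)=\ell(v')+\ell(v)$. Then
\[\Prob(u_s=v,\,u_t=u)=s^{\ell(v)}(t-s)^{\ell(v')}\,\bar t^{\,N-\ell(u)}\,\Up_v\Up_{v'}\Up_{uw_0}.\]
In particular $u_t$ has law $\Pl_{n,t}(u):=t^{\ell(u)}\,\bar t^{\,N-\ell(u)}\,\Up_u\Up_{uw_0}$, and $\Pl_{n,1/2}=\Pl_n$.
\end{proposition}
\begin{proof}
The joint density of the word and the times is $a_1\cdots a_N$. The event says that the letters used in $[0,s]$, $(s,t]$ and $(t,1]$, each group read backwards, are reduced words of $v$, $v'$ and $w_0u^{-1}$. For a given word, the set of suitable times has volume
\[\frac{s^{\ell(v)}}{\ell(v)!}\cdot\frac{(t-s)^{\ell(v')}}{\ell(v')!}\cdot\frac{\bar t^{\,N-\ell(u)}}{(N-\ell(u))!}.\]
Apply \eqref{macdonald} three times, and note that $\Up_{w_0u^{-1}}=\Up_{uw_0}$. The case $s=0$ gives the law of $u_t$.
\end{proof}
The reflection $u\mapsto uw_0$ carries $\Pl_{n,t}$ to $\Pl_{n,\bar t}$.

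\subsection{The lowest dot}
The next result will show that the base of $\Omega$ is not frozen.

\begin{proposition}\label{arcsine}
Let $b_k=\binom{2k}{k}4^{-k}$. Under $\Pl_n$ we have $\Prob(u(i)=1)=b_{i-1}b_{n-i}$. Hence $u^{-1}(1)/n$ converges in distribution to the arcsine law on $[0,1]$.
\end{proposition}
\begin{proof}
Let $v\in S_{n-1}$. The permutation $(v(1)+1,\ldots,v(n-1)+1,1)$ has Schubert polynomial $x_1\cdots x_{n-1}\Sch_v$. Indeed, this holds for the longest $v$, and multiplication by $x_1\cdots x_{n-1}$ commutes with $\partial_1,\ldots,\partial_{n-2}$. Moving the entry $1$ to position $i$ applies the operator $\partial_i\cdots\partial_{n-1}$.

We use this for $u$ and for $uw_0$, and sum over $v$ by means of \eqref{cauchy} for $S_{n-1}$. This shows that $\Prob(u(i)=1)$ is the value of
\[(\partial^x_i\cdots\partial^x_{n-1})(\partial^y_{n+1-i}\cdots\partial^y_{n-1})\ \prod_{j<n}x_jy_j\prod_{j+k<n}(x_j+y_k)\]
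when all the variables equal $1/2$. The operators act only on the $x_j$ with $j\geq i$ and the $y_k$ with $k\geq n+1-i$, and no factor $x_j+y_k$ contains one variable of each kind. So the value is $c_{i-1}c_{n-i}$, where
\[c_k:=2^{-k}\,\partial_1\cdots\partial_k\prod_{j=1}^kx_j\big(x_j+\tfrac12\big)^{k-j}\Big|_{x=1/2}\]
does not depend on $n$. Since $c_0=1$ and $\sum_ic_{i-1}c_{n-i}=1$ for every $n$, we have $\sum_kc_kz^k=(1-z)^{-1/2}$. Thus $c_k=b_k$. The limit follows from $b_k\sim(\pi k)^{-1/2}$.
\end{proof}

\section{Permutations as measures on the unit square}\label{sec:measures}
In this section $t\in(0,1)$ is fixed.

\subsection{The record measure}
Call $i$ a \emph{record} of $u\in S_n$ if $u(j)<u(i)$ for all $j$ with $i<j\leq n$. Put $u^{(i)}:=u\cdot(i\ \ n+1)\in S_{n+1}$. Then $i$ is a record if and only if $\ell(u^{(i)})=\ell(u)+1$.

\begin{defi}
Set $\omega_u(i):=\Up_{u^{(i)}}/\Up_u$ if $i$ is a record of $u$, and $\omega_u(i):=0$ otherwise. The \emph{record measure} of $u$ is
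\[\mu_u:=\frac tn\sum_{i=1}^n\omega_u(i)\,\delta_{(i/n,\,u(i)/n)}.\]
\end{defi}
The support of $\mu_u$ has no crossings, meaning that it contains no two points with $x_1<x_2$ and $y_1<y_2$. To describe the marginals, we define for $0\leq k\leq n$
\[r_k(u):=\sum_{\substack{u'\in S_n\\u\lessdot_ku'}}\frac{\Up_{u'}}{\Up_u}.\]

\begin{lemma}\label{records}
Let $u\in S_n$, $0\leq k\leq n$ and $0\leq m<n$.
\begin{enumerate}
\item We have $\sum_{i\leq k}\omega_u(i)=k-r_k(u)$. In particular $0\leq r_k(u)\leq k$, and $\mu_u$ has total mass $t$.
\item We have $\sum_{i:\,u(i)\leq m}\omega_u(i)=m-r_m(u^{-1})$.
\item Let $X=\max\{i:u(i)>m\}$. A record $i$ satisfies $u(i)>m$ if and only if $i\leq X$.
\item We have $\langle\alpha_tZ_k\Sch_u\rangle=t^{\ell(u)+1}\,\Up_u\,r_k(u)$.
\end{enumerate}
\end{lemma}
\begin{proof}
\begin{enumerate}
\item The permutations $u'\notin S_n$ with $u\lessdot_ku'$ are the $u^{(i)}$ where $i\leq k$ is a record. Evaluate \eqref{monk} at $x_1=x_2=\cdots=1$. For the total mass, note that $r_n(u)=0$.
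\item The inverse of $u^{(i)}$ is $(u^{-1})^{(u(i))}$, so $\omega_{u^{-1}}(u(i))=\omega_u(i)$. Apply part 1 to $u^{-1}$.
\item If $i>X$ then $u(i)\leq m$. If $i\leq X$ is a record then $u(i)\geq u(X)>m$.
\item Combine Monk's rule in $H$ with Lemma \ref{alpha}.\qedhere
\end{enumerate}
\end{proof}
Part 3 is where the absence of crossings enters. It implies that the mass of $\mu_u$ to the right of $X/n$ equals its mass at heights up to $m/n$. We can therefore locate $X$ once we know the two marginals.

\subsection{The first marginal}
The weights $\omega_u(i)$ measure the time that each wire has spent at the top of the network. Recall that $L_s=u_s^{-1}(n)$.

\begin{lemma}\label{occupation}
For $u\in S_n$ and $1\leq i\leq n$,
\[t\,\omega_u(i)=n\int_0^t\Prob(L_s=i\mid u_t=u)\,ds.\]
\end{lemma}
\begin{proof}
A wire which has been at the top stays above every wire with a larger label. So $L_s$ is a record of $u_t$ for $s\leq t$, and both sides vanish if $i$ is not a record of $u$.

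Let $i$ be a record, and consider the wires of a reduced word of $u^{(i)}$. The height $n+1$ is occupied first by the wire $n+1$ and last by the wire $i$. Each letter $n$ replaces the occupant by a wire with a smaller label. An intermediate occupant $j$ would satisfy $i<j\leq n$, and it would end above the wire $n+1$, whose final height is $u(i)$. This is impossible because $i$ is a record. Hence the letter $n$ occurs exactly once.

The word therefore gives a factorization $u^{(i)}=v's_nv$ with $v,v'\in S_n$ and $v(i)=n$. For any such $v,v'$ we have $v's_nv=v'v\cdot(i\ \ n+1)$, so $u=v'v$. Counting letters gives $\ell(u)=\ell(v')+\ell(v)$. Conversely, take a length-additive factorization $u=v'v$ with $v(i)=n$, and reduced words of $v$ and $v'$. Inserting $s_n$ between them gives a word for $u^{(i)}$ with $\ell(u)+1$ letters, which is then reduced. By \eqref{macdonald} and Euler's beta integral,
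\[t^{\ell(u)+1}\Up_{u^{(i)}}=n\sum\frac{\ell(v)!\,\ell(v')!}{(\ell(u)+1)!}\,t^{\ell(u)+1}\,\Up_v\Up_{v'}=n\int_0^t\sum s^{\ell(v)}(t-s)^{\ell(v')}\,\Up_v\Up_{v'}\,ds,\]
where the sums run over these factorizations. Divide by $t^{\ell(u)}\Up_u$ and use Proposition \ref{law}.
\end{proof}

\begin{lemma}\label{binomial}
The variable $L_t-1$ is binomial with parameters $n-1$ and $\bar t$.
\end{lemma}
\begin{proof}
Parts 1 and 4 of Lemma \ref{records} give $\langle\alpha_t(t-z_i)\Sch_u\rangle=t^{\ell(u)+1}\Up_u\,\omega_u(i)$. By \eqref{cauchy},
\[\sum_u\bar t^{\,N-\ell(u)}\,\Up_{uw_0}\Sch_u(z)=\prod_j(\bar t+z_j)^{n-j}.\]
Put $\xi=t-z$, $\eta=\bar t+z$ and $g_j=\xi^{j-1}\eta^{n-j}$, and let $\Gamma=\prod_jg_j(z_j)$. It follows that
\[\langle\Gamma\rangle=\sum_u\Pl_{n,t}(u)=1,\qquad\langle(t-z_i)\Gamma\rangle=\E[t\,\omega_{u_t}(i)].\]
By Lemma \ref{matrix}, this expectation is the coefficient $e_i$ in the identity of polynomials
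\[\xi g_i-(-1)^iz^n=\sum_{j=1}^ne_jg_j.\]
Substitute $z=t\eta-\bar t\xi$ on the left, and multiply the right side by $\xi+\eta=1$. The polynomials $\xi^k\eta^{n-k}$, $0\leq k\leq n$, are linearly independent. Comparing their coefficients for $0\leq k<i$, with $e_0=0$, we get
\[e_k+e_{k+1}=(-1)^{i-1-k}\binom nk\bar t^{\,k}t^{n-k}.\]
The alternating sum of these equations is $e_i=\sum_{k<i}\binom nk\bar t^{\,k}t^{n-k}$. By Lemma \ref{occupation}, also $e_i=n\int_0^t\Prob(L_s=i)\,ds$. This holds for every $t\in(0,1)$, and differentiating gives $\Prob(L_t=i)=\binom{n-1}{i-1}\bar t^{\,i-1}t^{n-i}$.
\end{proof}

We deduce that the first marginal of $\mu_{u_t}$ tends to the Lebesgue measure on $[\bar t,1]$. Set
\[\Phi_k(u):=t\sum_{i>k}\omega_u(i),\qquad\delta(u):=\max_{0\leq k\leq n}\left|\frac{\Phi_k(u)}n-\min\Big(t,1-\frac kn\Big)\right|.\]

\begin{proposition}\label{first}
We have $\E[\delta(u_t)]\to0$ as $n\to\infty$.
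\end{proposition}
\begin{proof}
By Lemma \ref{occupation},
\[\frac{\Phi_k(u_t)}n-\min\Big(t,1-\frac kn\Big)=\E\left[\int_0^t\big(\one[L_s>k]-\one[n(1-s)>k]\big)\,ds\ \Big|\ u_t\right].\]
Let $\epsilon>0$. The two indicators agree unless $|n(1-s)-k|\leq\epsilon n$ or $|L_s-n(1-s)|>\epsilon n$. The first condition holds on a set of times of length at most $2\epsilon$, and the second does not involve $k$. Lemma \ref{binomial} gives $\E[(L_s-n(1-s))^2]\leq n$. By Chebyshev's inequality, $\E[\delta(u_t)]\leq2\epsilon+1/(\epsilon^2n)$.
\end{proof}

\subsection{The second marginal}
Fix $m$ with $1\leq m<n$. Let $u$ have law $\Pl_{n,t}$, and write $w=u^{-1}$. Since $(uw_0)^{-1}=w_0w$, the probability of $w$ is
\begin{equation}\label{lawinverse}
t^{\ell(w)}\,\bar t^{\,N-\ell(w)}\,\Up_w\Up_{w_0w}.
\end{equation}
Consider the random variables
\[A:=t\,r_m(w),\qquad B:=\bar t\,r_m(w_0w).\]
Both take values in $[0,n]$. By parts 2 and 3 of Lemma \ref{records},
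\begin{equation}\label{link}
\Phi_X(u)=tm-A,\qquad\mbox{where }X=\max\{i:u(i)>m\}.
\end{equation}

\begin{proposition}\label{moments}
Let $\beta_p$ be a binomial variable with parameters $n$ and $p$. Then
\[\E[A]=\frac1{2\pi}\int_{\theta^2}^1\sqrt{\frac{p-\theta^2}{1-p}}\ \frac{\E[\min(\beta_p,m)]-mp}{p(1-p)}\,dp\qquad\mbox{and}\qquad\E[AB]\leq\E[A]^2.\]
\end{proposition}
\begin{proof}
Put $q=t\bar t=(1-\theta^2)/4$ and
\[Q(z):=(t-z)(\bar t-z)=\big(\tfrac12-z\big)^2-\tfrac{\theta^2}4,\qquad\Gamma:=\alpha_t\alpha_{\bar t}=\prod_{j=1}^nQ(z_j)^{j-1}.\]
By \eqref{parseval}, \eqref{lawinverse}, Lemma \ref{alpha} and part 4 of Lemma \ref{records},
\[\langle\Gamma\rangle=1,\qquad\langle Z_m\Gamma\rangle=\E[A],\qquad\langle Z_m^2\Gamma\rangle=\langle(\alpha_tZ_m)(\alpha_{\bar t}Z_m)\rangle=\E[AB].\]
Let $M$ be the matrix of multiplication by $z$ on $V$ in the basis $1,Q,\ldots,Q^{n-1}$. Lemma \ref{matrix} gives
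\begin{equation}\label{viaM}
\E[A]=\sum_{j\leq m}M_{jj},\qquad\E[AB]-\E[A]^2=\sum_{j\leq m<k}M_{jk}M_{kj}.
\end{equation}

To find $M$ we write $z$ as a superposition of the functions $(Q+c)^{-1}$. For $\lambda,\lambda'>0$,
\[\sqrt{\lambda'}-\sqrt\lambda=\frac1\pi\int_0^\infty\sqrt\sigma\left(\frac1{\lambda+\sigma}-\frac1{\lambda'+\sigma}\right)d\sigma.\]
Take $\lambda'=1/4$, $\lambda=(\frac12-z)^2$ and $c=\sigma+\theta^2/4$. For small real $z$ we obtain
\begin{equation}\label{superposition}
z=\frac1\pi\int_{\theta^2/4}^\infty\sqrt{c-\theta^2/4}\,\left(\frac1{Q+c}-\frac1{q+c}\right)dc.
\end{equation}
Since $Q(0)=q>0$, the integrand is $O((1+c)^{-3/2})$ uniformly for $z$ in a complex neighbourhood of $0$. We may thus take Taylor coefficients under the integral, and \eqref{superposition} holds in $V$.

Fix $c>0$ and set $p=c/(q+c)$. We claim that in $V$
\begin{equation}\label{resolvent}
\frac{Q^{j-1}}{Q+c}=\frac1c\sum_{k=1}^n(-c)^{j-k}\,\big(\one[j\leq k]-\Prob(\beta_p<k)\big)\,Q^{k-1}.
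\end{equation}
Let $Y=-Q/c$, so that $Q+c=c(1-Y)$. The right side of \eqref{resolvent}, multiplied by $Q+c$, telescopes:
\[(-c)^{j-1}(1-Y)\sum_{k=1}^n\big(\one[j\leq k]-\Prob(\beta_p<k)\big)Y^{k-1}=(-c)^{j-1}\big(Y^{j-1}-(1-p+pY)^n\big).\]
Now $1-p+pY=(q-Q)/(q+c)$ is divisible by $z$, so its $n$-th power is zero in $V$. What remains is $Q^{j-1}$. As $Q+c$ is invertible in $V$, the claim follows.

Let $j<k$. By \eqref{resolvent}, for every $c$ the $(k,j)$ entry of the matrix of $(Q+c)^{-1}$ has sign $(-1)^{k-j}$, and the $(j,k)$ entry has the opposite sign. The weight in \eqref{superposition} is nonnegative, so $M_{jk}M_{kj}\leq0$. With \eqref{viaM} this proves the inequality.

On the diagonal, \eqref{superposition} and \eqref{resolvent} give
\[M_{jj}=\frac1\pi\int_{\theta^2/4}^\infty\sqrt{c-\theta^2/4}\ \big(\Prob(\beta_p\geq j)-p\big)\,\frac{dc}c.\]
Sum over $j\leq m$, using $\sum_{j\leq m}\Prob(\beta_p\geq j)=\E[\min(\beta_p,m)]$. Finally change the variable to $p$, by means of
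\[c-\frac{\theta^2}4=\frac{p-\theta^2}{4(1-p)},\qquad\frac{dc}c=\frac{dp}{p(1-p)}.\qedhere\]
\end{proof}

\begin{example}
Take $n=3$, $m=2$ and $t=1/2$. For $w=123,132,213,231,312,321$ the probabilities \eqref{lawinverse} are $\frac18,\frac28,\frac18,\frac18,\frac28,\frac18$, and $r_2(w)$ equals $2,\frac12,2,0,1,0$. So $\E[A]=7/16$. The proposition gives $\frac1{2\pi}\int_0^1\sqrt{p/(1-p)}\,(1+p)\,dp=7/16$ as well.
\end{example}

\begin{corollary}\label{mean}
If $m/n\to y$, then $\E[A]/n\to G(t,y)$.
\end{corollary}
\begin{proof}
We have $\min(\beta_p,m)\geq m\beta_p/n$. Together with Jensen's inequality, this gives
\[0\leq\frac{\E[\min(\beta_p,m)]-mp}n\leq\min\Big(p,\frac mn\Big)-\frac{pm}n\leq p(1-p).\]
The integrand in Proposition \ref{moments}, divided by $n$, is therefore at most $(1-p)^{-1/2}$. Apply the law of large numbers and dominated convergence.
\end{proof}

\begin{lemma}\label{closedform}
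The function $G$ is continuous on $[0,1]^2$, concave in $y$, and satisfies $G(\bar t,y)=G(t,y)$. For $y\leq\theta^2$ it equals $y\min(t,\bar t)$. For $y>\theta^2$, with $\kappa=\sqrt{(1-y)/(y-\theta^2)}$,
\[G(t,y)=\frac1\pi\left(\sqrt{(1-y)(y-\theta^2)}+\arctan\kappa-\theta y\arctan(\theta\kappa)\right)-\frac{1-y}2.\]
\end{lemma}
\begin{proof}
The integrand in \eqref{defG} is concave in $y$, depends on $t$ only through $\theta^2$, and is at most $(1-p)^{-1/2}$. This gives the first assertions. For $\theta^2<y<1$, split the integral at $p=y$ and substitute $\rho=\sqrt{(p-\theta^2)/(1-p)}$:
\[G(t,y)=\frac{1-y}\pi\int_0^{1/\kappa}\frac{\rho^2\,d\rho}{1+\rho^2}+\frac y\pi\int_{1/\kappa}^\infty\left(\frac1{1+\rho^2}-\frac{\theta^2}{\theta^2+\rho^2}\right)d\rho.\]
The two integrals equal $1/\kappa-\pi/2+\arctan\kappa$ and $\arctan\kappa-\theta\arctan(\theta\kappa)$. For $y\leq\theta^2$ only the second term is present, with lower limit $0$, and it equals $y(1-|\theta|)/2$.
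\end{proof}

\section{Convergence of the frozen boundary}\label{sec:convergence}
It remains to show that the second marginal is concentrated. The two marginals are tied together by \eqref{link}, and this makes $A$ close to a function which changes little when two entries of $u$ are exchanged. Such a function has nearly the same correlation with $A$ as with $B$. The inequality of Proposition \ref{moments} then bounds the variance of $A$.

\begin{lemma}\label{exchange}
Let $f\colon S_n\to\R$ satisfy $|f(w)-f(w')|\leq D$ whenever $w\lessdot_mw'$ in $S_n$. Then $|\E[f(w)(A-B)]|\leq nD$.
\end{lemma}
\begin{proof}
For $w\lessdot_mw'$ in $S_n$ put $\gamma(w,w')=t^{\ell(w')}\,\bar t^{\,N-\ell(w)}\,\Up_{w'}\Up_{w_0w}$. The relation $w\lessdot_mw'$ is equivalent to $w_0w'\lessdot_mw_0w$. From \eqref{lawinverse} and the definitions of $A$ and $B$,
\[\E[f(w)A]=\sum_{w\lessdot_mw'}\gamma(w,w')f(w),\qquad\E[f(w)B]=\sum_{w\lessdot_mw'}\gamma(w,w')f(w').\]
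The difference is at most $D\sum\gamma(w,w')=D\,\E[A]\leq nD$ in absolute value.
\end{proof}

\begin{proposition}\label{pointwise}
For fixed $t,y\in(0,1)$ we have $X_n^+(t,y)\to x^+(t,y)$ in probability.
\end{proposition}
\begin{proof}
Take $u=u_t$ and $m=\lceil yn\rceil-1$, so that the variable $X$ in \eqref{link} equals $nX_n^+(t,y)$. Fix an integer $K\geq1$. Write $\delta=\delta(u)$ and $d=\lfloor2\delta n\rfloor+1$. By Proposition \ref{first}, the event
\[\mathcal E:=\{Kd+\delta n\leq t(1-y)n\}\]
has probability tending to $1$. On $\mathcal E$, equation \eqref{link} and $A\geq0$ give
\[\min(tn,n-X)\leq\Phi_X+\delta n\leq tyn+\delta n\leq tn-Kd.\]
So the minimum equals $n-X$, and we obtain
\begin{equation}\label{XA}
X-Kd\geq\bar tn,\qquad|X-(n-tm+A)|\leq\delta n\qquad\mbox{on }\mathcal E.
\end{equation}

Let $S=\{i:u(i)>m\}=\{w(m+1),\ldots,w(n)\}$, a set whose largest element is $X$. For $n$ large it has at least $K$ elements, and we define
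\[f(w):=\big(\mbox{the mean of the }K\mbox{ largest elements of }S\big)-(n-tm).\]
Passing from $w$ to $w'$ with $w\lessdot_mw'$ replaces one element of $S$. Hence $f$ satisfies the hypothesis of Lemma \ref{exchange} with $D=n/K$.

We claim that $f$ is close to $A$. If $\bar tn+d\leq k\leq n$, then $\Phi_{k-d}-\Phi_k\geq d-2\delta n>0$, so the interval $(k-d,k]$ contains a record. By \eqref{XA}, on $\mathcal E$ there are at least $K$ records in $(X-Kd,X]$. They belong to $S$ by part 3 of Lemma \ref{records}. Using \eqref{XA} again, we get $|f-A|\leq Kd+\delta n$ on $\mathcal E$. In all cases $|f-A|\leq2n$, and so $\E|f-A|=o(n)$.

Since $|A-B|\leq n$, Proposition \ref{moments} and Lemma \ref{exchange} now give
\[\operatorname{Var}(A)\leq\E[A(A-B)]=\E[f(A-B)]+o(n^2)\leq\frac{n^2}K+o(n^2).\]
As $K$ is arbitrary, $\operatorname{Var}(A)=o(n^2)$. By Corollary \ref{mean}, $A/n\to G(t,y)$ in probability. Then \eqref{XA} shows that $X/n\to1-ty+G(t,y)$.
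\end{proof}

We can now prove the results announced in the introduction.

\begin{proof}[Proof of Theorem \ref{main2}]
Proposition \ref{pointwise} gives the convergence of $X_n^+$ at each interior point of $[0,1]^2$. On the boundary of the square $G=0$. If $t\in\{0,1\}$ or $y=0$, then $X_n^+(t,y)$ is deterministic and tends to $1-ty$. If $y=1$, it equals $L_t/n$, which tends to $\bar t$ by Lemma \ref{binomial}.

By the reflection $u\mapsto uw_0$, the variable $X_n^-(t,y)$ has the same law as $1+\frac1n-X_n^+(\bar t,y)$. So it converges in probability to $1-x^+(\bar t,y)=x^-(t,y)$.

The functions $X_n^\pm$ are monotone in $y$. They are also nonincreasing in $t$, because a letter can change the set $\{i:u_t(i)\geq yn\}$ only by replacing one label with a smaller one. On each cell of a finite grid, $X_n^\pm$ therefore lies between two of its values at the corners. The limits $x^\pm$ are uniformly continuous. Hence convergence at the points of a sufficiently fine grid implies uniform convergence.
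\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Take $t=1/2$ and omit it from the notation. By Lemma \ref{closedform},
\[x^\pm(y)=\frac12\pm\frac1\pi\left(\sqrt{y(1-y)}+\arccos\sqrt y\right).\]
Put $y=(1-\cos\phi)/2$. Then $\sqrt{y(1-y)}=|\sin\phi|/2$ and $\arccos\sqrt y=|\phi-\pi|/2$. So $(\phi-\sin\phi)/(2\pi)$ equals $x^-(y)$ for $\phi\in[0,\pi]$, and $x^+(y)$ for $\phi\in[\pi,2\pi]$. It follows that $\mathcal C$ is the union of the two curves $x=x^\pm(y)$, and that $\Omega=\{(x,y):x^-(y)\leq x\leq x^+(y)\}$.

Every dot $(x,y)$ satisfies $X_n^-(y)\leq x\leq X_n^+(y)$. By Theorem \ref{main2}, with probability tending to $1$ all the dots lie within $\epsilon$ of $\Omega$. In particular, the points outside $\Omega$ are frozen.

The function $x^+$ is strictly decreasing. So for fixed $y<y'$ we have $X_n^+(y')<X_n^+(y)$ with probability tending to $1$. In that case the dot with abscissa $X_n^+(y)$ has its height in $[y,y')$. Apply this to consecutive points $y<y'$ of a fine subdivision of $[0,1]$, and argue in the same way with $x^-$. We find that, with probability tending to $1$, every point of $\mathcal C$ is within $\epsilon$ of a dot. Hence no point of $\mathcal C$ is frozen.

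Finally, the arcsine law gives positive mass to every open subinterval of $[0,1]$. By Proposition \ref{arcsine}, no point of $[0,1]\times\{0\}$ is frozen.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main3}]
By Lemma \ref{binomial}, $L_s/n\to1-s$ in probability. Suppose first that $t>s$. Then $L_s$ is a record of $u_t$, so
\[u_t(L_s)\geq yn\iff X_n^+(t,y)\geq L_s/n.\]
The function $x^+(t,\cdot)$ is continuous and concave, with $x^+(t,0)=1>1-s$ and $x^+(t,1)=1-t<1-s$. It therefore equals $1-s$ at exactly one point, is larger before that point and is smaller after it. The claim follows from Theorem \ref{main2}.

Suppose now that $t<s$. At time $t$ no wire with a label smaller than $L_s$ is above $L_s$, since such a wire would still be above it at time $s$. Thus $u_t(L_s)\geq yn$ if and only if $X_n^-(t,y)\leq L_s/n$. The function $x^-(t,\cdot)$ is continuous and convex, with $x^-(t,0)=0<1-s<1-t=x^-(t,1)$, and we conclude in the same way.
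\end{proof}

\end{document}
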